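\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}{\begin{trivlist}\item\noindent{\bf Proof:}\ }
                      {\hfill\rule{5pt}{5pt}\end{trivlist}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{The Threshold Functions Computed by Small Formulas\\
OR\\
Why One Third Cannot Be Grown Quickly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Probabilistic amplification yields formulas of logarithmic depth that
compute majority from $2$-out-of-$3$ gates alone. Cohen et
al.~\cite{CDI13} conjectured that $2$-out-of-$(k+1)$ gates likewise
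compute the threshold $n/k$ in logarithmic depth. We disprove this
conjecture for every $k\ge3$: such formulas have size
$n^{\Omega(\log\log n/\log\log\log n)}$. The same proof shows that $k$
players, each holding fewer than $n/k$ of $n$ elements, need more than
$O(\log n)$ bits of deterministic communication to name an element that
none of them holds. This answers a question of Kozachinskiy and
Podolskii~\cite{KP20}. We then determine, for every finite set of
connectives and every fixed $0<t<1/2$ for which the threshold $tn$ can be
expressed, whether it has formulas of polynomial size.

\noindent{\bf Keywords:} Formula complexity, threshold functions,
probabilistic amplification, random restrictions
\end{abstract}

\section{Introduction}

Von Neumann~\cite{vN56} and Moore and Shannon~\cite{MS56} observed that
composing a small monotone function with itself magnifies a small
difference in the probabilities of its inputs. Valiant~\cite{Va84} used
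this effect to obtain monotone formulas of logarithmic depth for the
majority function, and hence for all threshold functions. His argument
also works when the only connective is the majority of three and no
constants are available.

Brodsky and Pippenger~\cite{BP05} asked which functions arise when a
random formula is grown in this way from a given connective. For a
monotone connective the answer is governed by the fixed point of its
characteristic polynomial. They proved that, unless the connective is a
projection, a fixed point in $(0,1)$ is either $1/2$ or irrational. In
particular, iterating one monotone connective on uniformly chosen
variables never puts the threshold at $1/3$. This leaves open whether some
less regular formula could do so efficiently.

The question matters most for the $2$-out-of-$4$ connective, for which
$1/3$ is the highest threshold that can be expressed at all. The player
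emulation method of Hirt and Maurer~\cite{HM00} turns a formula over this
connective into a secure protocol that tolerates every coalition on which
the formula vanishes. Cohen, Damg{\aa}rd, Ishai, K\"olker, Miltersen, Raz
and Rothblum~\cite{CDI13} applied the method to formulas of logarithmic
depth, and obtained efficient protocols whose resilience approaches the
optimal fraction $1/3$. Their ``threshold from thresholds'' conjecture
asserts, in particular, that the threshold $n/k$ is computed exactly by
formulas of depth $O(\log n)$ over the $2$-out-of-$(k+1)$ connective, and
that these formulas can be constructed efficiently.

Kozachinskiy and Podolskii~\cite{KP20} proved the case $k=2$. Extending the
games of Karchmer and Wigderson~\cite{KW90}, they showed that the depth in
question is, up to a constant factor, the communication complexity of a
game in which $k$ players look for an element that none of them holds. For
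$k\ge3$ they constructed circuits of polynomial size and depth
$O(\log^2n)$, and asked whether depth $O(\log n)$ is possible. To our
knowledge no superlogarithmic lower bound was known. By Valiant's theorem,
none can come from a method that applies to arbitrary monotone formulas.

We show that for $k\ge3$ such formulas do not exist, whether constructible
or not. The size must be $n^{\Omega(\log\log n/\log\log\log n)}$
(Theorem~\ref{thm:main}). Even the weaker task of amplifying the
probability $(1-\epsilon)/k$ down to $1/(2k)$ takes size superpolynomial in
$1/\epsilon$. We also show that this is the only obstruction to polynomial
size for thresholds of fixed density below $1/2$
(Theorem~\ref{thm:class}).

The proof uses shrinkage under random restrictions, which goes back to
Subbotovskaya~\cite{Su61}. For De Morgan formulas the shrinkage exponent is
$2$ (H{\aa}stad~\cite{Ha98}). For read-once formulas H{\aa}stad, Razborov
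and Yao~\cite{HRY95} showed that it equals the amplification exponent of
Valiant and Boppana~\cite{Bo89}. We show that with three or more players
it is infinite, because any exponent can be increased by $1/2$. The
increase comes from a short Fourier computation, which shows that two of
the players rarely have a pivotal variable in common. To use this
computation repeatedly, we must pass from expected shrinkage to shrinkage
with high probability. For that step we adapt the method of Impagliazzo,
Meka and Zuckerman~\cite{IMZ19}, who cut a formula into pieces and treat
its frequent variables separately.

\section{Definitions}

A {\bf connective} is a Boolean function of at least one argument, and a
{\bf basis} is a finite set of connectives. A {\bf formula} over a basis
$\cB$ is a tree whose gates come from $\cB$ and whose leaves are variables.
Variables may be repeated freely. The {\bf size} of a formula is its number
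of leaves. We identify an input with the set of variables to which it
assigns $1$. The {\bf threshold function} $T^n_m$ has $n$ arguments, and
is $1$ when at least $m$ of them are $1$. The {\bf characteristic
polynomial} $A_F(p)$ is the probability that $F=1$ when the variables are
independently $1$ with probability $p$. Logarithms have base $2$, and
\[\lambda(x)=\frac{\log\log x}{\log\log\log x}.\]

A Boolean function is {\bf $k$-separating} if any $k$ inputs on which it
vanishes, not necessarily distinct, have a common zero coordinate. Examples
are $T^{k+1}_2$ and $T^n_{\lceil n/k\rceil}$. These functions form one of
the closed classes of Post~\cite{Po41}. Indeed, if a $k$-separating gate
vanishes on $k$ inputs, then so does one of its arguments, and we can
descend in this way to a leaf.

Until Section~\ref{sec:other}, the integer $k\ge3$ is fixed. Constants may
depend on $k$ and on the basis.

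A {\bf tuple} on a finite ground set $V$ is a sequence $(X_1,\ldots,X_k)$
of subsets of $V$. We think of $X_j$ as known only to player $j$. A {\bf
hole} of the tuple is an element of $V\setminus\bigcup_jX_j$. A {\bf
rectangle} is a set of tuples of the form
$R=\cA_1\times\cdots\times\cA_k$. It is a {\bf box} if each family $\cA_j$
is closed under taking subsets.

A {\bf protocol} is a binary tree whose leaves are labelled by elements of
$V$. Each internal node belongs to a player, who selects one of its
children as a function of his own set. The protocol {\bf solves} $R$ if
every tuple in $R$ reaches a leaf labelled by one of its holes. We write
$L(R)$ for the least number of leaves in a protocol that solves $R$, and
set $L(\emptyset)=0$. All rectangles considered below can be solved. Leaves
that no tuple of $R$ reaches can always be deleted.

A {\bf restriction} is a map $\rho:V\to\{1,\ldots,k,*\}$. Elements mapped
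to $*$ are {\bf free}, and the others are {\bf colored}. The color classes
form a tuple $X(\rho)=(\rho^{-1}(1),\ldots,\rho^{-1}(k))$. The rectangle
$R|\rho$ has the free elements as its ground set, and consists of the
tuples $(Y_1,\ldots,Y_k)$ such that
\[\bigl(Y_1\cup\rho^{-1}(1),\ldots,Y_k\cup\rho^{-1}(k)\bigr)\in R.\]
If $\rho$ is defined on more than the ground set of $R$, its other values
are ignored. We write $\rho\tau$ for $\rho$ followed by a restriction
$\tau$ of its free elements.

A random restriction of {\bf rate} $q$ treats the elements independently.
It leaves each one free with probability $q$, and otherwise gives it a
uniformly random color. Rates multiply under composition.

\begin{fact}\label{fact}
Let $R=\cA_1\times\cdots\times\cA_k$ be a rectangle.
\begin{enumerate}
\item If $R$ is a box, then so is $R|\rho$, and $R|\rho\neq\emptyset$ if
and only if $X(\rho)\in R$.
\item In any protocol that solves $R$, at least $L(R|\rho)$ leaves have
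labels that are free in $\rho$. Hence $L(R|\rho)\le L(R)$, and
$\E L(R|\rho)\le qL(R)$ at rate $q$.
\item Suppose that $R\ne\emptyset$ is solved by a protocol with $s$ leaves,
all labelled from $U\subseteq V$. Define the {\bf shadow} of $R$ on $U$ to
be the box on $U$ with factors
$\{Y: Y\subseteq X\cap U\mbox{ for some }X\in\cA_j\}$. The shadow is also
solved with $s$ leaves.
\end{enumerate}
\end{fact}
\begin{proof}
The first part is immediate. For the second, player $j$ adds $\rho^{-1}(j)$
to his set and follows the protocol; a colored element is then never the
output. For the third, he replaces his set by a superset in $\cA_j$ and
follows the protocol.
\end{proof}

\section{Turning Formulas into Protocols}

We need two constructions on trees. The first combines the passage from
formulas to games in~\cite{KP20} with the balancing argument of
Spira~\cite{Sp71}.

\begin{lemma}\label{lem:protocol}
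For every basis $\cB$ of $k$-separating connectives there is a constant $a$
such that every formula $F$ of size $s$ over $\cB$ satisfies
$L\bigl(F^{-1}(0)^k\bigr)\le(2s)^a$.
\end{lemma}
\begin{proof}
See Appendix.
\end{proof}

The second cuts a protocol into small pieces. It is an analogue of the
decompositions of formulas in~\cite{IMZ19,Ta14}.

\begin{lemma}\label{lem:cut}
Let $B$ be a positive integer, and let $R$ be a rectangle on $V$ with
$L(R)>B$. There are boxes $R_1,\ldots,R_M$ on ground sets
$U_1,\ldots,U_M\subseteq V$ such that $M\le(2k+4)L(R)/B$, each box has
$|U_a|\le B$ and $L(R_a)\le B$, and for every restriction $\rho$,
\[L(R|\rho)\le\sum_{a=1}^M L(R_a|\rho).\]
\end{lemma}
\begin{proof}
See Appendix.
\end{proof}

\section{Shrinking Protocols}

Call a pair $(b,u)$ of positive integers {\bf good} if every box $R$ with
$L(R)\le2^b$ satisfies $\E L(R|\rho)\le1$ at rate $2^{-u}$. The ratio $b/u$
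plays the role of a shrinkage exponent. By Fact~\ref{fact}, every pair
$(u,u)$ is good. In this section we find good pairs with arbitrarily large
ratio.

A {\bf decision tree} queries elements of the ground set adaptively, never
repeating a query, and branches in $k$ ways according to the color of the
element queried. Each leaf determines a restriction $\sigma$, which colors
just the elements queried on the way to it. The tree is a {\bf refutation}
of a box $R$ if $R|\sigma=\emptyset$ at every leaf.

\begin{lemma}\label{lem:ref}
If a box $R$ has a refutation of depth at most $h$, then $L(R)\le k^h$.
\end{lemma}
\begin{proof}
The players walk down the refutation. At a node that queries $i$, they say
in turn whether they hold $i$, and follow the color of the first player who
does. If nobody holds $i$, they output it. A tuple of $R$ cannot reach a
leaf $\sigma$, since it would then contain $X(\sigma)$ componentwise, which
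would put $X(\sigma)$ in $R$. So the protocol needs at most one leaf for
each internal node of the refutation.
\end{proof}

\subsection{Using a Third Player}

Let $R=\cA_1\times\cdots\times\cA_k$ be a box, and let
$X(\rho)=(X_1,\ldots,X_k)$. A free element $i$ is {\bf critical} for $\rho$
if $X_j\in\cA_j$ and $X_j\cup\{i\}\notin\cA_j$ for both $j=1$ and $j=2$.
The next lemma is the only essential use of the assumption $k\ge3$.

\begin{lemma}\label{lem:critical}
At rate $q\le1/2$, the expected number of critical elements is at most
$kq$.
\end{lemma}
\begin{proof}
Let $f$ and $g$ be the indicator functions of $\cA_1$ and $\cA_2$, and let
$x$ and $y$ be the indicator vectors of $X_1$ and $X_2$. Let $D_if$ be the
value of $f$ with coordinate $i$ set to $0$, minus its value with
coordinate $i$ set to $1$. Since $R$ is a box, $D_if$ and $D_ig$ take only
the values $0$ and $1$. They do not depend on coordinate $i$, so the
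expected number of critical elements is
\[q\sum_i\E\bigl[D_if(x)\,D_ig(y)\bigr].\]

Put $p=(1-q)/k$ and $v=p(1-p)$. Each of $x$ and $y$ has independent
coordinates with mean $p$. Expand $f$ and $g$ in the orthonormal basis
$\phi_S(x)=\prod_{i\in S}\bigl((x_i-p)/\sqrt v\bigr)$; see~\cite{OD14}. Then
\[D_if=-\frac1{\sqrt v}\sum_{S\ni i}\hat f(S)\,\phi_{S\setminus\{i\}},\]
and similarly for $g$. The pairs $(x_i,y_i)$ are independent, and
$x_iy_i=0$. Hence $\E[\phi_S(x)\phi_{S'}(y)]$ vanishes if $S\ne S'$, and
equals $r^{|S|}$ if $S=S'$, where $r=-p/(1-p)$. Therefore
\[\sum_i\E\bigl[D_if(x)\,D_ig(y)\bigr]
  =\frac1v\sum_{S\ne\emptyset}|S|\,r^{|S|-1}\hat f(S)\hat g(S).\]
Since $p\le1/3$, we have $|r|\le1/2$, and so $|S|\,|r|^{|S|-1}\le1$. The
variances of $f$ and $g$ are at most $1/4$. By the Cauchy--Schwarz
inequality, the right side is at most $1/(4v)$. Finally,
$v\ge\frac1{2k}\cdot\frac23$, so $1/(4v)\le k$.
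\end{proof}

With two players, $r$ tends to $-1$ as $q$ tends to $0$, and the terms of
high degree are not damped. With three they are, and it follows that a box
which has become simple has almost always become empty. The counting in the
next proof is in the style of Razborov's proof of the switching
lemma~\cite{Ra95}.

\begin{lemma}[The Extinction Lemma]\label{lem:extinct}
Let $R$ be a box and $q\le1/2$. Let $\rho$ have rate $2q$, and let $\tau$
be a further restriction of rate $1/2$. The probability that $R|\rho$ has a
refutation of depth at most $h$, and that $R|\rho\tau\ne\emptyset$, is at
most $(k+1)^hkq$.
\end{lemma}
\begin{proof}
Fix a $\rho$ for which such a refutation exists, and fix the refutation.
Given $\tau$ with $X(\rho\tau)\in R$, we extend $\tau$ to a restriction
$\tau'$ while walking down the refutation. Suppose the current node queries
$i$. If $i$ is already colored, follow its color. If $i$ is free, and can
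be given a color that keeps the tuple of color classes in $R$, give it the
least such color and follow that color. Otherwise stop.

The tuple of color classes stays in $R$, so the walk never reaches a leaf.
It therefore stops at a free element, and this element is critical for
$\rho\tau'$.

The walk can be recovered from $\tau'$, by following colors until the first
free element is met. Thus $\tau$ is obtained from $\tau'$ by freeing some
subset of at most $h$ known elements. Freeing an element multiplies the
probability of a restriction of rate $1/2$ by $k$. The preimages of $\tau'$
therefore have total probability at most $(k+1)^h$ times that of $\tau'$.
Consequently
\[\Pr_\tau[R|\rho\tau\ne\emptyset]\le
  (k+1)^h\Pr_\tau[\rho\tau\mbox{ has a critical element}].\]
Average over $\rho$, and apply Lemma~\ref{lem:critical} to $\rho\tau$,
which has rate $q$.
\end{proof}

\subsection{Using a Good Pair}

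Fix an integer $c$ with $2^c\ge(k+1)^{22}$. Throughout this subsection,
$(b,u)$ is a good pair with $b\ge u\ge12c$, and we write $B=2^b$ and
$q=2^{-u}$. We first show that shrinkage is nearly certain once a few
elements have been colored.

\begin{lemma}\label{lem:step}
For every box $R$ on $V$ there is a set $H\subseteq V$, with $|H|\le B^5$,
that has the following property. If $\sigma$ is any coloring of $H$, and
$\rho$ is a restriction of rate $q$ on $V\setminus H$, then
\[\Pr\left[L(R|\sigma\rho)>\frac{4k+8}{B}\,L(R)\right]\le e^{-2B}.\]
\end{lemma}
\begin{proof}
If $L(R)\le B$, let $H$ be the set of labels of an optimal protocol, or the
empty set if $R=\emptyset$. Then $R|\sigma=\emptyset$.

Otherwise take the boxes $R_1,\ldots,R_M$ of Lemma~\ref{lem:cut}. Let $d_i$
be the number of ground sets $U_a$ that contain $i$, so that
$\sum_id_i\le MB$. Let $H=\{i:d_i>M/B^4\}$. Then $|H|\le B^5$.

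Put $Z=\sum_aL(R_a|\sigma\rho)$. Each $R_a|\sigma$ is a box with
$L(R_a|\sigma)\le B$, so $\E Z\le M$ because $(b,u)$ is good. Changing
$\rho$ at one element $i$ changes $Z$ by at most $Bd_i$, and
\[\sum_{i\notin H}(Bd_i)^2\le B^2\cdot\frac M{B^4}\cdot MB=\frac{M^2}B.\]
McDiarmid's inequality~\cite{Mc89} states that a function of independent
variables, which the $i$th variable can change by at most $c_i$, exceeds
its mean by $z$ with probability at most $\exp(-2z^2/\sum_ic_i^2)$. Hence
$\Pr[Z>2M]\le e^{-2B}$. The claim follows, since $L(R|\sigma\rho)\le Z$ and
$2M\le(4k+8)L(R)/B$.
\end{proof}

We now apply this lemma $m$ times. A random restriction need not color the
exceptional sets, but one further restriction colors nearly all of their
elements. The few that remain become the queries of a refutation.

\begin{lemma}\label{lem:switch}
Let $1\le m\le B$ and $h\ge1$ be integers, and let $R$ be a box with
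$L(R)\le2^{m(b-c)}$. If $\rho$ has rate $2q^mB^{-8}$, then the probability
that $R|\rho$ has no refutation of depth at most $h$ is at most
\[k^h\bigl(me^{-2B}+B^{-h}\bigr).\]
\end{lemma}
\begin{proof}
Choose a uniformly random coloring $\chi:V\to\{1,\ldots,k\}$.
Independently, choose sets
\[V=V_0\supseteq V_1\supseteq\cdots\supseteq V_m\supseteq W.\]
Here $V_s$ retains each element of $V_{s-1}$ independently with probability
$q$, and $W$ retains each element of $V_m$ independently with probability
$2B^{-8}$. Let $\rho$ leave $W$ free and agree with $\chi$ elsewhere. It has
the required rate.

Define boxes $R^{(0)}=R,R^{(1)},\ldots,R^{(m)}$ as follows. At stage $s$,
let $H_s$ be the set that Lemma~\ref{lem:step} gives for $R^{(s-1)}$,
chosen by a fixed rule. Color $H_s$ according to $\chi$. Then color every
remaining element outside $V_s$ according to $\chi$, and let $R^{(s)}$ be
the resulting box. Its ground set lies in $V_s$.

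This process reads $\chi$ only on the elements that it colors. So,
conditional on the earlier stages and on the colors of $H_s$, the second
half of stage $s$ is a random restriction of rate $q$. By
Lemma~\ref{lem:step}, with probability at least $1-me^{-2B}$ we have
\[L(R^{(m)})\le\left(\frac{4k+8}B\right)^m2^{m(b-c)}<1,\]
which means that $R^{(m)}=\emptyset$.

The set $H=\bigcup_sH_s$ has at most $B^6$ elements, and is determined by
$\chi$ and $V_1,\ldots,V_m$. Hence
\[\Pr\bigl[|H\cap W|\ge h\bigr]\le(B^6\cdot2B^{-8})^h\le B^{-h}.\]
Call an outcome {\bf bad} if $R^{(m)}\ne\emptyset$ or $|H\cap W|\ge h$. A
bad outcome has probability at most $me^{-2B}+B^{-h}$.

Now fix the sets $V_s$ and $W$, and fix $\chi$ outside $W$. This determines
$\rho$. The process becomes a decision tree on $W$, which queries the
elements of $H_1\cap W,H_2\cap W,\ldots$ one at a time.

Suppose that no coloring of $W$ is bad. Then this tree has depth less than
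$h$. At each leaf $\sigma$, the restriction $\rho\sigma$ extends the
restriction that produced $R^{(m)}=\emptyset$. So the tree is a refutation
of $R|\rho$.

Suppose instead that some coloring of $W$ is bad. Follow its branch for $h$
queries, or to its end if that comes first. Every coloring that gives the
same answers to these queries is also bad. So the conditional probability
of a bad outcome is at least $k^{-h}$. This second case therefore arises
with probability at most $k^h(me^{-2B}+B^{-h})$.
\end{proof}

Together with the Extinction Lemma, this gives a new good pair. The term
$u'$ in the formula for $b'$ is the gain.

\begin{proposition}\label{prop:boost}
For every integer $m$ with $1\le m\le\sqrt B$, the pair $(b',u')$ is good,
where
\[u'=mu+8b\qquad\mbox{and}\qquad b'=m(b-3c)+u'.\]
\end{proposition}
\begin{proof}
Put $q'=2^{-u'}=q^mB^{-8}$, $B_1=2^{m(b-c)}$ and $h=2m+8$. Generate a
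restriction of rate $q'$ as $\rho\tau$, where $\rho$ has rate $2q'$ and
$\tau$ has rate $1/2$. Since $B\ge2^{10}$, we have
$mB^h\le B^{2\sqrt B+9}\le e^{2B}$. The probability in
Lemma~\ref{lem:switch} is therefore at most $2k^hB^{-h}$.

First let $R$ be a box with $L(R)\le B_1$. If $R|\rho$ has a refutation of
depth at most $h$, then $L(R|\rho\tau)\le k^h$ by Lemma~\ref{lem:ref}. In
any case $L(R|\rho\tau)\le B^m$. Lemmas~\ref{lem:extinct}
and~\ref{lem:switch} give
\[\E L(R|\rho\tau)\le k^h\cdot(k+1)^hkq'+B^m\cdot2k^hB^{-h}.\]
Because $b\ge u$, we have $B^{m-h}=B^{-m-8}\le q'$. Hence
\begin{equation}\label{eq:small}
\E L(R|\rho\tau)\le(k+2)(k+1)^{2h}q'\le(k+1)^{4m+18}q'\le2^{cm-u'}.
\end{equation}
This is at most $1$, since $u\ge c$.

Now let $B_1<L(R)\le2^{b'}$. Apply Lemma~\ref{lem:cut} with $B_1$ in place
of $B$, and apply~(\ref{eq:small}) to each piece. We obtain
\[\E L(R|\rho\tau)\le(2k+4)\,2^{b'-m(b-c)}\,2^{cm-u'}=(2k+4)2^{-cm}\le1.\]
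\end{proof}

\subsection{Raising the Exponent}

\begin{proposition}\label{prop:sequence}
For every $j\ge1$ there is a good pair $(b_j,u_j)$ with
\[b_j=\frac{j+1}2\,u_j\qquad\mbox{and}\qquad
  12c\le u_j\le12c\cdot10^{j-1}(j!)^2.\]
The sequence $u_j$ is strictly increasing.
\end{proposition}
\begin{proof}
Take $b_1=u_1=12c$. Given $(b_j,u_j)$, apply Proposition~\ref{prop:boost}
with $m=8(j+1)^2$. This is allowed because
$m\le2^{3c(j+1)}\le2^{b_j/2}$. Put
\[u_{j+1}=u'=\bigl(8(j+1)^2+4(j+1)\bigr)u_j\le10(j+1)^2u_j,\]
which is an even integer. Substituting $mb_j=\frac{j+1}2(u'-8b_j)$ into the
formula for $b'$ gives
\[b'-\frac{j+2}2\,u'=\frac{u'}2-4(j+1)b_j-3cm
                    =\frac{u'}2-\frac{mu_j}4-3cm.\]
This is nonnegative, since $u'\ge mu_j$ and $u_j\ge12c$. A good pair
remains good when its first entry is decreased, so we may take
$b_{j+1}=\frac{j+2}2u_{j+1}$.
\end{proof}

\begin{theorem}\label{thm:protocol}
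Let $\epsilon>0$ be sufficiently small, and let $\rho$ have rate
$\epsilon$. Every rectangle $R$ with $\Pr[X(\rho)\in R]\ge1/2$ satisfies
\[L(R)\ge(1/\epsilon)^{\Omega(\lambda(1/\epsilon))}.\]
\end{theorem}
\begin{proof}
Replacing $R$ by its shadow on the whole ground set, we may assume that it
is a box. Put $\ell=\log(1/\epsilon)$, and let $j$ be the largest index
with $u_j\le\ell/4$. Then $\ell/4<u_{j+1}\le2^{O(j\log j)}$, so
$j=\Omega(\log\ell/\log\log\ell)$.

Let $m=\lfloor(\ell-3)/u_j\rfloor$. For $\ell\ge12$ we have
$mu_j\ge\ell/2$. We may generate $\rho$ by $m$ restrictions of rate
$2^{-u_j}$, followed by one of rate at most $1/8$.

Write $B=2^{b_j}$, and note that $(2k+4)/B\le B^{-1/2}\le1/2$. Since
$(b_j,u_j)$ is good, Lemma~\ref{lem:cut} shows that a restriction of rate
$2^{-u_j}$ takes any box $R'$ to a box whose expected value of $L$ is at
most $1+B^{-1/2}L(R')$. After $m$ such restrictions, the expected value is
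at most $2+B^{-m/2}L(R)$. Using Fact~\ref{fact} for the last restriction,
we get
\[\frac12\le\Pr[R|\rho\ne\emptyset]\le\E L(R|\rho)
         \le\frac18\bigl(2+B^{-m/2}L(R)\bigr).\]
Thus $L(R)\ge B^{m/2}$, and
$\log L(R)\ge(j+1)mu_j/4\ge(j+1)\ell/8$.
\end{proof}

\section{Growing Threshold Functions}

\subsection{At the Extremal Density}

A $k$-separating function cannot vanish on all $k$ classes of a coloring,
so it satisfies $A_F(1/k)\ge1/k$. Every probability below $1/k$ can be
driven towards $0$, and the next theorem bounds the cost of doing so.

\begin{theorem}\label{thm:amp}
Let $k\ge3$, and let $\cB$ be a basis of $k$-separating connectives. For
sufficiently small $\epsilon>0$, every formula $F$ over $\cB$, in any
number of variables, that satisfies
\[A_F\left(\frac{1-\epsilon}k\right)\le\frac1{2k}\]
has size $(1/\epsilon)^{\Omega(\lambda(1/\epsilon))}$.
\end{theorem}
\begin{proof}
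At rate $\epsilon$, each color class contains each variable independently
with probability $(1-\epsilon)/k$. By the union bound, $F$ vanishes on all
$k$ classes with probability at least $1/2$. Apply
Theorem~\ref{thm:protocol} and Lemma~\ref{lem:protocol} to $F^{-1}(0)^k$.
\end{proof}

For $k=2$ the conclusion is false. The characteristic polynomial of $T^3_2$
has slope $3/2$ at its fixed point $1/2$, so $O(\log(1/\epsilon))$ levels
suffice. Our main result now follows.

\begin{theorem}\label{thm:main}
Let $k\ge3$.
\begin{enumerate}
\item Over any basis of $k$-separating connectives, and in particular over
$\{T^{k+1}_2\}$, every formula for $T^n_{\lceil n/k\rceil}$ has size
$n^{\Omega(\lambda(n))}$ and depth $\Omega(\lambda(n)\log n)$.
\item If each of $k$ players holds fewer than $n/k$ elements of
$\{1,\ldots,n\}$, then every deterministic protocol that finds an element
held by nobody uses $\Omega(\lambda(n)\log n)$ bits in the worst case.
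\end{enumerate}
\end{theorem}
\begin{proof}
Let $F=T^n_{\lceil n/k\rceil}$ and $\epsilon=k\sqrt{2/n}$. By Chebyshev's
inequality,
\[A_F\left(\frac{1-\epsilon}k\right)\le\frac{n/k}{(\epsilon n/k)^2}
  =\frac1{2k}.\]
Theorem~\ref{thm:amp} gives the bound on size. The bound on depth follows
because the connectives have bounded arity. The inputs of the game form the
box $F^{-1}(0)^k$, to which Theorem~\ref{thm:protocol} applies as above,
and a protocol that uses $d$ bits has at most $2^d$ leaves.
\end{proof}

This disproves the conjecture of~\cite{CDI13} for every $k\ge3$. With the
circuits of~\cite{KP20}, it also shows that over $\{T^{k+1}_2\}$ a
symmetric function can have circuits of polynomial size but no formulas of
polynomial size. When $k\ge4$, negated variables do not help.

\begin{corollary}
Let $k\ge4$ and $n=km+1$. The first part of Theorem~\ref{thm:main} remains
true if the leaves may be negated variables.
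\end{corollary}
\begin{proof}
The protocol constructed for Lemma~\ref{lem:protocol} finds a leaf that is
$0$ for all $k$ players, whatever literals label the leaves. Give player
$k$ a fixed set of $m$ variables. Give each other player at most $m$ of the
remaining $(k-1)m+1$ variables. No variable is held by everybody, so the
leaf that is found is not negated, and it names a hole. This solves the
game for $k-1\ge3$ players, which requires $n^{\Omega(\lambda(n))}$ leaves
by the proof of Theorem~\ref{thm:main}.
\end{proof}

\subsection{At Other Densities}\label{sec:other}

Away from the extremal density, ordinary amplification succeeds. The
following argument is of the kind used in~\cite{Va84,CDI13}, and its first
step is that of~\cite{HM00}.

\begin{proposition}\label{prop:upper}
Let $k\ge2$ and $0<t<1/k$. Then $T^n_{\lceil tn\rceil}$ has formulas of
depth $O(\log n)$ over $\{\vee,T^{k+1}_2\}$.
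\end{proposition}
\begin{proof}
Write $\alpha=T^{k+1}_2$. Suppose that any $k$ inputs in some family have a
common zero coordinate. Then some formula over $\{\alpha\}$ vanishes on the
whole family, by induction on its size. For at most $k$ inputs, a variable
suffices. Otherwise choose $k$+1 members, take the $k+1$ formulas for the
families obtained by omitting one of them, and combine these with $\alpha$.

In particular, for every $n_0$ there is a formula $G$ in $n_0$ variables
that vanishes on all inputs of weight less than $n_0/k$. If $n_0$ is a
large enough constant, then $A_G(p)\le(k+1)^{-2}$ for all $p\le t$.

Form a complete tree of $\alpha$-gates of depth $d$. Put a copy of $G$ at
each leaf, and choose all arguments of all copies independently and
uniformly from $x_1,\ldots,x_n$. Since $A_\alpha(p)\le(k+1)^2p^2/2$, this
formula is $1$ with probability at most $2^{-2^d}$ on each input of weight
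less than $tn$. Take the least $d$ with $2^d>n$. Some choice of arguments
then gives a formula $Z$ of depth $O(\log n)$ that vanishes on all these
inputs.

By Valiant's theorem~\cite{Va84}, $T^n_{\lceil tn\rceil}$ has a formula of
depth $O(\log n)$ over $\{\wedge,\vee\}$. Replace each gate $y\wedge z$ by
$\alpha(y,z,Z,\ldots,Z)$. This never decreases the output, and leaves it
unchanged when $Z=0$. So the new formula computes the same function.
\end{proof}

\begin{theorem}\label{thm:class}
Let $0<t<1/2$, and let $\cB$ be any basis that can express
$T^n_{\lceil tn\rceil}$ for all large $n$.
\begin{enumerate}
\item If $t=1/k$ for an integer $k$, and every connective in $\cB$ is
$k$-separating, then these functions require formulas of size
$n^{\Omega(\lambda(n))}$ over $\cB$.
\item In every other case they have formulas of depth $O(\log n)$, and
hence of polynomial size, over $\cB$.
\end{enumerate}
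\end{theorem}
\begin{proof}
The first case is Theorem~\ref{thm:main}. For the second, choose $k\ge2$
with $1/(k+1)\le t<1/k$. By Proposition~\ref{prop:upper}, it is enough to
express $\vee$ and $T^{k+1}_2$ over $\cB$.

For one large $n$, divide the arguments of $T^n_{\lceil tn\rceil}$ into
nearly equal groups, and identify the arguments within each group. Two
groups give $\vee$. If $1/K<t<2/K$, then $K$ groups give $T^K_2$. When
$t>1/(k+1)$, we take $K=k+1$ and are done.

When $t=1/(k+1)$, we obtain $T^{k+2}_2$ in this way. By assumption, some
$\beta\in\cB$ vanishes on inputs $Z_1,\ldots,Z_{k+1}$ that together cover
all its arguments. For the $i$th argument of $\beta$, substitute the
disjunction of those variables $y_j$ for which $i\in Z_j$. The resulting
function $\gamma(y_1,\ldots,y_{k+1})$ vanishes on every input of weight
one. Hence
\[T^{k+1}_2(y_1,\ldots,y_{k+1})=T^{k+2}_2(y_1,\ldots,y_{k+1},\gamma).\]
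\end{proof}

Exchanging $0$ and $1$ gives the dual classification for densities above
$1/2$.

\section{Conclusion}

The $2$-out-of-$(k+1)$ connective reaches its highest threshold with
formulas of polynomial size when $k=2$, and for no larger $k$. The
difference lies in one correlation. In a random partition into two parts,
each part determines the other. With three parts it does not, and this is
enough to make the shrinkage exponent infinite.

We have not determined the exact order of the depth. It lies between
$\Omega(\log n\,\log\log n/\log\log\log n)$ and the bound $O(\log^2n)$
of~\cite{KP20}, and we expect the upper bound to be nearer the truth. The
main loss in our argument comes from the exceptional set in
Lemma~\ref{lem:step}, whose size is polynomial in $B$ rather than in
$1/q$. The case $k=3$ with negated variables also remains open, because
Lemma~\ref{lem:critical} depends on monotonicity.

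\appendix

\section{Proofs of Lemmas \ref{lem:protocol} and \ref{lem:cut}}

\subsection{Proof of Lemma~\ref{lem:protocol}}
\begin{proof}
Let $r$ bound the arities in $\cB$. The players maintain a common formula
over $\cB$. Each player has his own value for each leaf, and under his
values the formula evaluates to $0$. Initially the formula is $F$, and the
values come from the players' inputs.

Suppose that the current formula has $s'>4r$ leaves. Descend from the root,
always into a largest subformula, until a subformula $G$ with at most
$s'/2$ leaves is reached. It has more than $s'/(2r)$ leaves. Each player
announces his value of $G$. If all these values are $0$, the players
continue with $G$. Otherwise they replace $G$ by a new leaf that carries
the announced values. In either case at most $(1-1/(4r))s'$ leaves remain.

After $O(\log(2s))$ rounds there are at most $4r$ leaves, and the players
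announce all their values. Since the connectives are $k$-separating, some
leaf is $0$ for every player. Every new leaf is $1$ for some player, so
this leaf belongs to $F$, and its variable is a hole. The protocol uses
$O(\log(2s))$ bits, and so has at most $(2s)^a$ leaves.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cut}}
\begin{proof}
Fix an optimal protocol for $R$. For a node $v$, let $s(v)$ be the number
of leaves below $v$. Let $R(v)$ be the rectangle of tuples in $R$ that
reach $v$; its $j$th factor consists of the sets in $\cA_j$ that are
consistent with the moves of player $j$ on the path to $v$. We describe a
procedure by which the players divide $R(v)$ into rectangles, called {\bf
parts}, each of which can be solved with at most $B$ leaves.

If $s(v)\le B$, then $R(v)$ is a single part. Otherwise descend from $v$,
always to a child with the most leaves. Let $w$ be the last node on this
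path with $s(v)-s(w)<B$. It is not a leaf, and each of its children has at
most $s(v)-B$ leaves below it.

The players say in turn whether their sets lie in the corresponding factors
of $R(w)$, and stop at the first negative answer. This produces at most $k$
rectangles whose tuples never reach $w$. Each is solved by the subtree at
$v$ with the subtree at $w$ deleted, and we make each of them a part. If
all the answers are positive, the owner of $w$ makes his move, and the
procedure continues at the child that he selects.

We claim that, when $s(v)>B$, the number of parts is at most $g(s(v))$,
where $g(s)=(k+2)(2s/B-1)$. Write $s=s(v)$ and use induction. According as
zero, one or two children of $w$ have more than $B$ leaves below them, the
number of parts is at most
\[k+2,\qquad k+1+g(s-B),\qquad\mbox{or}\qquad k+(k+2)(2s/B-2).\]
Each of these is at most $g(s)$. So $R$ is divided into at most
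$(2k+4)L(R)/B$ parts.

For the $a$th nonempty part, let $U_a$ be the set of labels of an optimal
protocol, and let $R_a$ be the shadow of the part on $U_a$. Then
$|U_a|\le B$, and $L(R_a)\le B$ by Fact~\ref{fact}.

Finally, let $(Y_1,\ldots,Y_k)\in R|\rho$. The players run the dividing
procedure on the sets $Y_j\cup\rho^{-1}(j)$. If it ends in the $a$th part,
then $(Y_1\cap U_a,\ldots,Y_k\cap U_a)\in R_a|\rho$, and they finish with
an optimal protocol for that box. A part with $R_a|\rho=\emptyset$ is never
reached, and can be deleted. The resulting protocol solves $R|\rho$ with at
most $\sum_aL(R_a|\rho)$ leaves.
\end{proof}

\end{document}
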